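\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,cite}
\usepackage[margin=2.2cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\ext}{\mathrm{ext}}
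\newcommand{\av}[1]{\Vert #1\Vert_{\mathrm{av}}}
\newcommand{\step}[1]{\medskip\noindent\underline{Step #1:}}

\begin{document}

\title{Infinite-Volume Dynamics of Lattice Fermions and Quantum Spins with Coulomb and Dipolar Interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct the thermodynamic limit of the time evolution of fermions and quantum spins on $\Z^3$ with unscreened Coulomb and dipole--dipole forces, added to any translation- and gauge-invariant finite-range interaction. The results hold for all times and coupling strengths, without Kac normalization. A bulk dynamics exists in the representation of every translation-invariant state of finite Coulomb energy density. A large sample, prepared in an ergodic state with normal charge fluctuations, follows this bulk dynamics in a classical, shape-dependent field. That field is the unique solution to a self-consistency equation, namely the macroscopic quasi-static Maxwell equations with a non-linear constitutive law. For Coulomb forces we also prove a Lieb--Robinson bound that is uniform in the volume and decays like $|x|^{-3+o(1)}$ at every fixed time.
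\end{abstract}

\tableofcontents

\section{Introduction}

The construction of infinite-volume quantum lattice dynamics goes back to Robinson \cite{Robinson} in 1968 and to Lieb and Robinson \cite{LR} in 1972. In the same years, the free energy was shown to have a thermodynamic limit for the two basic long-range forces of condensed matter. Griffiths \cite{Griffiths} treated dipolar forces in 1968, and Lebowitz and Lieb \cite{LL} treated Coulomb forces in 1969. This equilibrium theory is still being completed, see \cite{BGW} and, for classical dipoles in an applied field, the recent paper \cite{Jiang}. To our knowledge, the corresponding dynamical problem has remained open, even on a lattice: does the time evolution of an interacting quantum system with such forces have a thermodynamic limit, and what is it?

The obstacle is the lack of summability. Since 2006 \cite{HK,NOS}, Lieb--Robinson bounds and the existence of the dynamics are known for pair interactions decaying like $|x|^{-\alpha}$ in dimension $d$, provided $\alpha>d$. In three dimensions this excludes both the Coulomb case $\alpha=1$ and the dipolar case $\alpha=3$. For $\alpha\leq d$, the general bounds of \cite{Storch,Guo} have rates that diverge with the volume. Lemm and Wessel \cite{LW} obtain volume-independent commutator bounds for all $\alpha>0$, but for Hamiltonians whose terms commute, which rules out hopping. Norm convergence of the dynamics cannot be expected in any case, because distant charges and dipoles produce a field of order one in the bulk. In the 1980s, Morchio and Strocchi \cite{MS} accordingly proposed to remove an infrared cutoff in a weak topology and to let the limit involve classical ``variables at infinity''. In their general framework, convergence is a hypothesis. On the macroscopic side, Canc\`{e}s and Stoltz \cite{CS} derived in 2012 the time-dependent Maxwell--Gauss equation of a crystal, starting from the linear response of the Hartree model rather than from the many-body problem.\medskip

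For \emph{mean-field} interactions, the analogous problem is solved. Extending an idea of Haag \cite{Haag}, Bru and de Siqueira Pedra \cite{BP1,BP2} consider general sums of short-range and mean-field terms. They show that space averages become classical variables in the representation of a periodic state. The limit is then a state-dependent, non-autonomous, short-range dynamics, fixed by a self-consistency equation that they solve by means of Lieb--Robinson bounds. We apply this idea to Coulomb and dipolar forces.

These forces differ from those of \cite{BP1,BP2} in that they have \emph{no separation of scales}: every dyadic shell around a site contributes a term of order one to its equations of motion. We therefore split the field at a finite distance $R$. The near field is estimated by absolute values, at a cost $R^{Ct}$. The far field is not small, but it is almost classical, as it commutes with time-evolved local observables up to $O(R^{-1})$. It can thus be moved onto the state vector, where Plancherel's theorem replaces summability. This yields a stability estimate on a time interval that does not depend on the state. We use it, one interval after the other, to compare the true dynamics with short-range dynamics whose cutoff and classical field are adapted to the evolving state.

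Several tools are borrowed from other contexts. The splitting of the potential is of Ewald type. Balancing a logarithmic rate against a power of the cutoff recalls Yudovich's uniqueness proof for the Euler equation \cite{Yudovich}. The passage to macroscopic fields is a form of two-scale convergence \cite{BMW}. Our Coulomb Lieb--Robinson bound uses commutators between terms of the Hamiltonian, rather than their norms, in the spirit of \cite{PS}.\medskip

We prove four theorems:

\begin{itemize}
\item Theorem \ref{thm LR} is a volume-independent Lieb--Robinson bound for lattice fermions with hopping and unscreened Coulomb interaction, valid at all times.

\item Theorem \ref{thm bulk} removes the infrared cutoff for Coulomb and dipolar forces. It gives a flow on the translation-invariant states of finite Coulomb energy. For quantum spins, these are \emph{all} translation-invariant states.

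\item Theorem \ref{thm sc} gives the global existence and uniqueness of the self-consistent macroscopic field in a sample of given shape.

\item Theorem \ref{thm limit} identifies the thermodynamic limit of finite samples with the bare interactions and open boundaries.
\end{itemize}

\noindent Section \ref{sect model} defines the models and Section \ref{sect screened} their short-range approximations. The theorems are stated in Section \ref{sect limit} and proved in Section \ref{sect proofs}. Section \ref{sect ellipsoid} treats ellipsoids and shows that the limit does depend on the shape.

\begin{remark}[Scope]\mbox{}\newline
We do not treat particles in the continuum. The convergence in Theorem \ref{thm limit} holds in the mean over the position in the sample, and no rate is given. In the presence of dipolar forces, our operator-norm Lieb--Robinson bound is only a short-time one. The other three theorems hold for all times.
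\end{remark}

\begin{notation}\mbox{}\newline
\emph{(i)} $\langle x\rangle\doteq\ee+|x|$, and $\hat g(k)\doteq\sum_x g(x)\ee^{-ik\cdot x}$, with the same sign convention on $\R^3$. On $\Z^3$, $\nabla_jg(x)\doteq g(x+e_j)-g(x)$ and $\nabla_j^*g(x)\doteq g(x-e_j)-g(x)$. Derivatives on $\R^3$ are written $\partial$.\newline
\emph{(ii)} Unless stated otherwise, constants $C$ depend only on the model data of Section \ref{sect ham} and on a fixed cutoff function. They are independent of the volume, the state, the cutoff lengths and the external fields. A subscript indicates a further dependence.
\end{notation}

\section{Algebraic Formulation of Lattice Systems with Charges and Dipoles\label{sect model}}

\subsection{Observables and Representations}

Let $\mathrm{S}$ be a finite set. Let $a_{x,\mathrm{s}}$, $x\in\Z^3$, $\mathrm{s}\in\mathrm{S}$, satisfy the canonical anti-commutation relations, and put $n_x\doteq\sum_{\mathrm{s}}a^*_{x,\mathrm{s}}a_{x,\mathrm{s}}$. For finite $\Lambda\subseteq\Z^3$, the algebra $\cA_\Lambda$ consists of the polynomials in $a_{x,\mathrm{s}},a^*_{x,\mathrm{s}}$, $x\in\Lambda$, that commute with $\sum_{x\in\Lambda}n_x$. These elements are called local, and their norm closure $\cA$ is the algebra of gauge-invariant observables. Translations act by automorphisms $\alpha_x$, and we write $A_x\doteq\alpha_x(A)$.

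The cyclic representation of a state $\omega$ acts on a Hilbert space $\cH$ with cyclic vector $\Omega$. We omit the symbol of the representation. If $\omega$ is translation-invariant, then $U_xA\Omega\doteq A_x\Omega$ defines a unitary group $U_x=\ee^{i\bk\cdot x}$, where $\bk$ has its spectrum in the torus $(-\pi,\pi]^3$. The state is \emph{ergodic} if the spectral projection of $\bk$ at $0$ is the projection $P_\Omega$ onto $\mathbb{C}\Omega$.

\subsection{Local Hamiltonians\label{sect ham}}

Fix a cube $Q\doteq\{0,\ldots,\ell\}^3$ with $\ell\geq1$, and the following data:

\begin{itemize}
\item a self-adjoint $h\in\cA_Q$, containing the hopping and any finite-range interaction;
\item the charge $q\doteq\mathfrak{q}(n_0-\varrho)$, where $\mathfrak{q}\in\R$, and $\varrho\in\R$ is a background density;
\item the magnetic moment $m=(m^1,m^2,m^3)$, any triple of self-adjoint elements of $\cA_{\{0\}}$.
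\end{itemize}

\noindent The Coulomb potential and the dipolar kernel are
\[
v(x)\doteq\frac{1}{4\pi|x|}\ ,\qquad K_{\mathrm{m}}(x)_{jl}\doteq-\partial_j\partial_lv(x)=\frac{|x|^2\delta_{jl}-3x_jx_l}{4\pi|x|^5}\ ,\qquad x\neq0\ ,
\]
and both are set to zero at $x=0$. A \emph{sample} is a union $\Lambda$ of translates of $Q$, and $\Lambda^\circ\doteq\{y:y+Q\subseteq\Lambda\}$.

\begin{definition}[Hamiltonians]\label{def ham}\mbox{}\newline
The Hamiltonian of a finite sample in an electric potential $\varphi:\Z^3\to\R$ and a magnetic field $\beta:\Z^3\to\R^3$ is
\[
H_\Lambda\doteq\sum_{y\in\Lambda^\circ}h_y+\frac12\sum_{x,y\in\Lambda}\big(v(x-y)q_xq_y+m_x\cdot K_{\mathrm{m}}(x-y)m_y\big)+\sum_{x\in\Lambda}\big(\varphi(x)q_x-\beta(x)\cdot m_x\big)\ .
\]
We call $f\doteq(-\nabla\varphi,\beta):\Z^3\to\R^6$ the external field.
\end{definition}

\noindent For quantum spins, take for $\cA$ the usual spin algebra and put $q=0$. All proofs below then apply unchanged.

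\subsection{Initial States}

\begin{definition}[Admissible states]\label{def states}\mbox{}\newline
Let $\omega$ be translation-invariant and let $\mu_\omega$ be the spectral measure of $\bk$ in the vector $q\Omega$. We say that $\omega$ has finite Coulomb energy, and write $\omega\in\mathfrak{S}$, if $\int_{k\neq0}|k|^{-2}\mu_\omega(\mathrm{d}k)<\infty$. It has normal charge fluctuations if, for all finitely supported $g$,
\begin{equation}
\Big\Vert\sum_xg(x)q_x\Omega\Big\Vert^2\leq C_\omega\sum_x|g(x)|^2\ .\label{normal}
\end{equation}
\end{definition}

\noindent Condition (\ref{normal}) says that $\mu_\omega$ has a bounded density, so it implies $\omega\in\mathfrak{S}$. For $\varrho=\omega(n_0)$, it holds whenever the truncated density correlations are summable. It also holds for all translation- and gauge-invariant quasi-free states, such as Fermi seas. Both conditions are void when $q=0$.

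\section{Screened Interactions and Their Dynamics\label{sect screened}}

\subsection{Infrared Cutoffs}

Fix a smooth radial function $\chi:\R^3\to[0,1]$, supported in the open unit ball and equal to $1$ near $0$. For $r\in[1,\infty)$ let
\[
w_r(x)\doteq\frac{1}{(2\pi)^3}\int_{\R^3}\frac{\chi(rk)}{|k|^2}\,\ee^{ik\cdot x}\dd k=r^{-1}w_1(x/r)\ ,
\]
and let $w_\infty\doteq0$. On $\Z^3$ we define
\[
v_r\doteq v-w_r\ ,\qquad(K^r_{\mathrm{e}})_{jl}\doteq\nabla_j\nabla_l^*v_r\ ,\qquad(K^r_{\mathrm{m}})_{jl}\doteq(K_{\mathrm{m}})_{jl}+\partial_j\partial_lw_r\ ,
\]
as well as the $6\times6$ matrices $K^r\doteq K^r_{\mathrm{e}}\oplus K^r_{\mathrm{m}}$ and $G^r\doteq K^\infty-K^r$. Replacing $v,K_{\mathrm{m}}$ with $v_r,K^r_{\mathrm{m}}$ in Definition \ref{def ham} gives the Hamiltonian $H^r_\Lambda$. Thus $r=\infty$ is the bare model.

\begin{lemma}[Estimates on the kernels]\label{lem kernel}\mbox{}\newline
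\emph{(i)} For $r<\infty$, $v_r$ and $K^r$ decay faster than any power, uniformly for $r$ in bounded sets. For finite $R\geq1$ and $r\in[R,\infty]$,
\[
|K^r(x)|\leq C\langle x\rangle^{-3}\ ,\qquad|K^r(x)-K^R(x)|\leq C(R+|x|)^{-3}\ ,\qquad\sum_x|K^R(x)|\leq C\log(\ee R)\ .
\]
Moreover, $|w_R|\leq C/R$ and $\sum_x|\nabla w_R(x)|^2\leq C/R$.\newline
\emph{(ii)} For $r<\infty$, convolution by $G^r$ has the symbol
\[
\hat G^r(k)=\chi(rk)\,|k|^{-2}\big(\zeta(k)\zeta(k)^*\oplus kk^{\mathrm{T}}\big)\ ,\qquad\zeta_j(k)\doteq\ee^{ik_j}-1\ .
\]
We set $\hat G^r(0)\doteq0$. These symbols are uniformly bounded and tend to zero pointwise as $r\to\infty$. For finite $a,a'$, the identity $\hat K^a-\hat K^{a'}=\hat G^{a'}-\hat G^a$ holds at every $k$, and $|\hat K^a|\leq C$.
\end{lemma}

\begin{proof}
The function $(1-\chi)|k|^{-2}$ is a smooth symbol. Hence $v-w_1$ and its derivatives decay rapidly on $|x|\geq1$, while $w_1$ is smooth. By scaling, $|\partial^\gamma w_r(x)|\leq C_\gamma(r+|x|)^{-1-|\gamma|}$ on $\R^3$, and $|\partial^\gamma v_r(x)|\leq C_{\gamma,n}|x|^{-1-|\gamma|}(r/|x|)^n$ for $|x|\geq r$ and all $n$. This gives (i). The formula in (ii) holds because $\chi(r\,\cdot)$ is supported inside $(-\pi,\pi)^3$. Finally, $\hat K^a-\hat K^{a'}$ and $\hat G^{a'}-\hat G^a$ agree almost everywhere, and both are continuous, since the latter vanishes near $0$. Taking $a'=1$ bounds $\hat K^a$.
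\end{proof}

\subsection{Non-Autonomous Evolutions}

A \emph{protocol} on $[0,T]$ consists of a piecewise constant sign $\sigma(t)=\pm1$, a piecewise constant cutoff $r(t)\in[1,\infty]$, and functions $\varphi(t,x),\beta(t,x)$ that are integrable in $t$. On a finite sample it defines automorphisms $\tau_t\equiv\tau_t^\Lambda$ of $\cA$ by
\begin{equation}
\tau_t(A)=A+\int_0^t\sigma(s)\,\tau_s\big(i[H^{r(s)}_\Lambda(s),A]\big)\dd s\ .\label{heis}
\end{equation}
By gauge invariance, adding a function of $t$ to $\varphi$ has no effect on $\cA_\Lambda$. Running one protocol up to time $t$ and then a second one for a time $s$ gives $\tau_t\circ\tau'_s$. The inverse $\tau_t^{-1}$ comes from the \emph{reversed} protocol, in which the parameters are run backwards and $\sigma$ is replaced with $-\sigma$.

The only external result needed for the four theorems is the following standard one.

\begin{proposition}[Quasi-locality of screened dynamics]\label{prop SR}\mbox{}\newline
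Fix $r_0,T<\infty$, $\varepsilon>0$ and a local $A$. There is a cube $\Gamma$ such that $\Vert\tau^\Lambda_t(A)-\tau^\Gamma_t(A)\Vert\leq\varepsilon$ for all $t\leq T$, all finite samples $\Lambda\supseteq\Gamma$ and all protocols with $r(\cdot)\leq r_0$.
\end{proposition}

\begin{proof}
Pass to the interaction picture with respect to the one-site terms containing $\varphi$ and $\beta$. This changes neither the supports nor the norms of the other terms. By Lemma \ref{lem kernel} (i), they form a uniformly bounded short-range interaction for the decay function $(1+|x-y|)^{-4}$. The assertion is then the usual convergence estimate, see \cite[Proposition 3.8 (ii)]{BP1} and \cite{NSY}.
\end{proof}

Suppose that $r(\cdot)$ is finite and that $f(t,x)=f(t)$ is independent of $x$. Then $\tau^\Lambda_t(A)$ converges in norm as $\Lambda\uparrow\Z^3$, and we call the limit a \emph{homogeneous evolution}. It commutes with translations, satisfies (\ref{heis}) for local $A$, and obeys the above rules for composition and inversion. Moreover, $\tau_t(A)$ is norm-continuous in $t$ and in $f\in L^1([0,T];\R^6)$. From now on, an \emph{evolution} is either an evolution on a finite sample or a homogeneous one. In the second case, $\Lambda=\Z^3$ and all cutoffs are finite.

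\subsection{Fields, Currents and Equations of Motion}

For a cutoff $a$, the microscopic field in the sample $\Lambda$ is $F^a_x\doteq(E^a_x,B^a_x)\in\cA^6$, where
\[
E^a_x\doteq-\sum_{y\in\Lambda}(\nabla v_a)(x-y)q_y\ ,\qquad B^a_x\doteq-\sum_{y\in\Lambda}K^a_{\mathrm{m}}(x-y)m_y\ .
\]
Join $0$ to each point of $Q$ by a fixed lattice path in $Q$. Telescoping along these paths gives triples $p^u$, $u\in Q$, of real linear combinations of the charges in $Q$ such that, for every function $g$,
\begin{equation}
\sum_{u\in Q}\big(g(u)-g(0)\big)q_u=\sum_{u\in Q}\nabla g(u)\cdot p^u\ .\label{paths}
\end{equation}
The currents are
\[
J\doteq\sum_{u\in Q}\alpha_{-u}\big(i[h,p^u]\big)\ ,\qquad J^\Lambda_x\doteq\sum_{u\in Q:\,x-u\in\Lambda^\circ}\alpha_{x-u}\big(i[h,p^u]\big)\ .
\]
So $J^\Lambda_x$ vanishes outside $\Lambda$ and equals $J_x$ inside $\Lambda$, away from the boundary. The \emph{polarization} of an evolution is
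\begin{equation}
\sP_x(t)\doteq\Big(\int_0^t\sigma(s)\tau_s(J^\Lambda_x)\dd s\ ,\ \mathbf{1}_\Lambda(x)\,\tau_t(m_x)\Big)\in\cA^6\ .\label{pol}
\end{equation}

The algebra $\cA_Q$ is a direct sum of full matrix algebras. Let $\bb=(b^\nu)_{\nu\leq N}$ be the column of its matrix units. They have norm one and form an orthonormal basis for the Hilbert--Schmidt product.

\begin{lemma}[Equations of motion]\label{lem motion}\mbox{}\newline
\emph{(i)} For $z\in\Lambda^\circ$ and $A\in\cA_{z+Q}$,
\begin{equation}
[E^a_x,A]=-\sum_{u\in Q}K^a_{\mathrm{e}}(x-z-u)\,[p^u_z,A]\ .\label{Ecomm}
\end{equation}
\emph{(ii)} For every evolution and every cutoff $a$, which need not be the one of the evolution,
\begin{equation}
\tau_t(F^a_x)=(E^a_x,0)-\big(K^a*\sP(t)\big)_x\ .\label{field}
\end{equation}
\emph{(iii)} There are Hermitian $N\times N$ matrices $M^{u,j}$ and $Z^r$, with $|Z^r-Z^{r'}|\leq C/\min(r,r')$, such that for $x\in\Lambda^\circ$ and almost every $t$,
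\begin{align}
\partial_t\tau_t(\bb_x)&=-i\sigma\,\bM_x(t)\,\tau_t(\bb_x)+i\sigma\sum_{y\in\Lambda^\circ:\,|y-x|_\infty\leq\ell}[\tau_t(h_y),\tau_t(\bb_x)]\ ,\label{motion}\\
\bM_x(t)&\doteq\sum_{u\in Q}\sum_{j=1}^6\big(\tau_t(F^{r(t)}_{x+u})+f(t,x+u)\big)_j\,M^{u,j}+Z^{r(t)}\ .\notag
\end{align}
In particular, $\bM_x(t)$ is a self-adjoint $N\times N$ matrix over $\cA$.
\end{lemma}

\begin{proof}
(i) Since $A$ commutes with the total charge in $z+Q$, this is (\ref{paths}) for $g(u)=-(\nabla_jv_a)(x-z-u)$.

(ii) The magnetic component holds by definition. The only terms of the Hamiltonian that do not commute with all charges are the $h_y$. Summing (\ref{Ecomm}) over $A=h_y$ gives $i[H^r_\Lambda,E^a_x]=-(K^a_{\mathrm{e}}*J^\Lambda)_x$, and we integrate. In the homogeneous case all series converge absolutely.

(iii) For self-adjoint $A\in\cA_Q$ we have $[A,\bb]=M(A)\bb$, and the scalar matrix $M(A)$ is Hermitian by orthonormality. The pair interaction has the form $\frac12\sum\kappa_{il}A_iA_l$, where $\kappa$ is real and symmetric and the $A_i$ run over the charges and the components of the moments. For any $b$, Leibniz's rule gives
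\begin{equation}
\Big[\frac12\sum_{i,l}\kappa_{il}A_iA_l\,,\,b\Big]=\sum_i\Big(\sum_l\kappa_{il}A_l\Big)[A_i,b]-\frac12\sum_{i,l}\kappa_{il}[A_l,[A_i,b]]\ .\label{quadratic}
\end{equation}
Take for $b$ the entries of $\bb_x$. In the last sum only $A_i,A_l$ located in $x+Q$ contribute. The last term is therefore $-Z^r\bb_x$, with $Z^r=\frac12\sum\kappa_{il}M(A_i)M(A_l)$ summed over the cube $Q$. This matrix is Hermitian, and Lemma \ref{lem kernel} (i) controls its dependence on $r$. In the first sum, and in the term containing $\varphi$, we subtract the value of the electric potential at $x$, which gauge invariance allows, and we use (\ref{paths}). This gives (\ref{motion}), with $M^{u,j}$ the matrix associated with the $j$-th component of $(p^u,m_u)$.
\end{proof}

The fields are not bounded in norm uniformly in the volume and the cutoff, but in (\ref{motion}) they only generate a unitary rotation from the left. We exploit this through Duhamel's formula: if $\bM$ is self-adjoint and integrable in time, then
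\begin{equation}
\partial_tY=-i\sigma\bM Y+Y_1\qquad\text{implies}\qquad\Vert Y(t)\Vert\leq\Vert Y(0)\Vert+\int_0^t\Vert Y_1(s)\Vert\dd s\ ,\label{duhamel}
\end{equation}
for columns $Y$ with entries in $\cA$ or in $\cH$.

\section{Limit Coulomb and Dipolar Dynamics\label{sect limit}}

\subsection{Lieb--Robinson Bounds}

\begin{theorem}[Volume-independent Lieb--Robinson bounds]\label{thm LR}\mbox{}\newline
There are constants $C$ and $C_0\geq1$ with the following property. Take any evolution on a sample $\Lambda$, any $x,z\in\Lambda^\circ$, and $A\in\cA_{x+Q}$, $A'\in\cA_{z+Q}$ of norm at most one.\newline
\emph{(i)} If $m=0$ then, for all $t\geq0$,
\[
\Vert[\tau_t(A),A']\Vert\leq C\langle x-z\rangle^{-3}\exp\Big(Ct\sqrt{\log\langle x-z\rangle}\Big)\ .
\]
\emph{(ii)} For arbitrary $m$ and $t\leq1/C_0$, $\ \Vert[\tau_t(A),A']\Vert\leq C\langle x-z\rangle^{-3+C_0t}$.
\end{theorem}

\begin{proof}
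See Section \ref{sect proof LR}.
\end{proof}

The decay in (i) is almost two powers faster than that of the potential, because a local observable can only create a dipole. For purely dipolar systems, (ii) is also within reach of known path expansions \cite{CL} and is in line with the constant signaling time found in \cite{Guo} for $\alpha=d$.

\subsection{Bulk Dynamics}

Fix $T>0$, a sign function $\sigma$ and $f\in L^1([0,T];\R^6)$. A sequence $(\tau^n)$ of homogeneous evolutions with sign $\sigma$, cutoffs $r_n(\cdot)$ and fields $f_n$ is called \emph{approximating} if $\min r_n\to\infty$ and $f_n\to f$ in $L^1$. We omit $\sigma$ from the notation.

\begin{theorem}[Removal of the infrared cutoff]\label{thm bulk}\mbox{}\newline
Let $\omega\in\mathfrak{S}$ and $t\in[0,T]$.\newline
\emph{(i)} For every $A\in\cA$ and every approximating sequence, $\tau^n_t(A)$ converges strongly on $\cH$. The limit $\tau^{\omega,f}_t(A)$ is independent of the sequence, and $\tau^{\omega,f}_t$ is a representation of $\cA$ with cyclic vector $\Omega$.\newline
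\emph{(ii)} The state $\omega^f_t\doteq\langle\Omega,\tau^{\omega,f}_t(\cdot)\Omega\rangle$ belongs to $\mathfrak{S}$, and it is ergodic if $\omega$ is. Moreover, $\omega^f_{t+s}=(\omega^f_t)^{f(t+\cdot)}_s$ for $0\leq s\leq T-t$, the sign function being shifted like $f$.\newline
\emph{(iii)} For $f=0$, with $\sigma=-1$ representing negative times, the maps $\omega\mapsto\omega^0_t$, $t\in\R$, form a group of affine bijections of $\mathfrak{S}$.
\end{theorem}

\begin{proof}
This follows from Lemmata \ref{lem cauchy} and \ref{lem concat}, see the end of Section \ref{sect proof bulk}.
\end{proof}

The convergence in (i) extends to every periodic state whose average over translations is in $\mathfrak{S}$. Indeed, such a state is dominated by a multiple of its average, so its cyclic representation is a subrepresentation of that of the average.

\subsection{Self-Consistency Equations}

Let $\sigma=1$ and $\omega\in\mathfrak{S}$. The bulk dynamics defines the \emph{constitutive law}
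\[
\cP_t[f]\doteq\Big(\int_0^t\omega^f_s(J)\dd s\ ,\ \omega^f_t(m)\Big)\in\R^6\ .
\]
It gives the electric polarization and the magnetization as functionals of the past of the field.

The shape of the sample is a non-empty bounded open set $\cO\subseteq\R^3$ whose boundary has Lebesgue measure zero. Let $\Pi$ be the orthogonal projection of $L^2(\R^3;\R^6)$ with symbol $\hat\Pi(\xi)\doteq|\xi|^{-2}(\xi\xi^{\mathrm{T}}\oplus\xi\xi^{\mathrm{T}})$. For a field $f(t,X)$, we write $\mathbf{1}_\cO\cP_t[f]$ for the function equal to $\cP_t[f(\cdot,X)]$ at $X\in\cO$ and to zero elsewhere.

\begin{theorem}[Self-consistent macroscopic field]\label{thm sc}\mbox{}\newline
For every $\omega\in\mathfrak{S}$, $T>0$ and $f^\ext\in C([0,T];L^2(\cO;\R^6))$, there is a unique $f$ in the same space such that
\begin{equation}
f(t)=f^\ext(t)-\Pi\big(\mathbf{1}_\cO\cP_t[f]\big)\quad\text{on }\cO\ ,\qquad t\in[0,T]\ .\label{sc}
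\end{equation}
\end{theorem}

\begin{proof}
See Section \ref{sect proof sc}.
\end{proof}

Extend $f-f^\ext$ to $\R^3$ by the right-hand side of (\ref{sc}). Its electric and magnetic parts are then curl-free, while those of $f-f^\ext+\mathbf{1}_\cO\cP_t[f]$ are divergence-free. These are the quasi-static Maxwell equations in matter.

\subsection{Thermodynamic Limit of Finite Samples}

Let $\Lambda_L$ be the union of all lattice translates of $Q$ contained in $L\cO$. A macroscopic field is \emph{regular} if it has the form $(-\partial_X\Phi,\mathcal{B})$, with $\Phi$, $\partial_X\Phi$ and $\mathcal{B}$ continuous on $[0,T]\times\R^3$. It acts on $\Lambda_L$ through
\begin{equation}
\varphi(t,x)=L\,\Phi(t,x/L)\ ,\qquad\beta(t,x)=\mathcal{B}(t,x/L)\ .\label{scaling}
\end{equation}
Fix a regular field $f^\ext$, possibly zero. Let $\tau^L$ be the evolution on $\Lambda_L$ generated by the bare Hamiltonian of Definition \ref{def ham} in this field, so that $r=\infty$ and $\sigma=1$.

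\begin{theorem}[Thermodynamic limit]\label{thm limit}\mbox{}\newline
Let $\omega$ be ergodic with normal charge fluctuations, and let $f$ be the solution to (\ref{sc}). Then, for all $t\in[0,T]$, $A\in\cA$ and $\psi\in\cH$,
\[
\lim_{L\to\infty}\int_\cO\Big\Vert\Big(\alpha_{-\lfloor LX\rfloor}\circ\tau^L_t\circ\alpha_{\lfloor LX\rfloor}(A)-\tau_t^{\omega,f(\cdot,X)}(A)\Big)\psi\Big\Vert^2\dd X=0\ .
\]
\end{theorem}

\begin{proof}
See Section \ref{sect proof limit}.
\end{proof}

In particular, the state near the macroscopic point $X$ at time $t$ converges to $\omega_t^{f(\cdot,X)}$, in measure with respect to $X$. Since the convergence is strong, all multi-time correlation functions of observables located near $X$ converge in the same sense.

\section{Technical Proofs\label{sect proofs}}

Throughout, $\cN$ is the indicator function of $\{x\in\Z^3:|x|_\infty\leq\ell\}$. We repeatedly use that $J^\Lambda_x$ and $m_x$, for $x\in\Lambda$, are linear combinations with bounded coefficients of the $b^\nu_y$ with $y\in\Lambda^\circ$ and $|y-x|_\infty\leq\ell$.

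\subsection{Proof of the Lieb--Robinson Bounds\label{sect proof LR}}

It suffices to treat finite samples, since homogeneous evolutions are norm limits of these. Put $c_x(t)\doteq\Vert[\tau_t(\bb_x),A']\Vert$ for $x\in\Lambda^\circ$, and $c_x\doteq0$ otherwise. Let $\rho(x)\doteq\langle x\rangle^{-3}$. By (\ref{Ecomm}), (\ref{field}) and Lemma \ref{lem kernel} (i), for any cutoff $a$,
\[
\Vert[\tau_s(F^a_x),A']\Vert\leq C\rho(x-z)+C\int_0^s(\rho*c(s'))_x\dd s'+C\Vert m\Vert\,(\rho*c(s))_x\ .
\]
Take the commutator of (\ref{motion}) with $A'$ and apply (\ref{duhamel}) to $Y=[\tau_t(\bb_x),A']$. We obtain
\begin{equation}
c_x(t)\leq C(1+t)\rho(x-z)+C\int_0^t\Big((\cN*c(s))_x+(t-s+\Vert m\Vert)(\rho*c(s))_x\Big)\dd s\ .\label{volterra}
\end{equation}
Splitting the sum into the regions $|y|\leq|x|/2$, $|x|/2<|y|\leq2|x|$ and $|y|>2|x|$ shows that
\[
\sum_y\langle x-y\rangle^{-3}\langle y\rangle^{-3+\vartheta}\leq C\langle x\rangle^{-3+\vartheta}\log\langle x\rangle\ ,\qquad\text{uniformly for }\vartheta\in[0,1]\ .
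\]
For $\lambda\geq1$, $\varepsilon>0$ and $t\leq1/\varepsilon$, consider
\[
g_x(t)\doteq C'\langle x-z\rangle^{-3+\varepsilon t}\,\ee^{\lambda t}\ .
\]
With $l\doteq\log\langle x-z\rangle\geq1$ we have $g_x(s)=g_x(t)\ee^{-(\lambda+\varepsilon l)(t-s)}$. Hence the integral term of (\ref{volterra}), evaluated on $g$, is at most
\[
C\Big(\frac{1+\Vert m\Vert l}{\lambda+\varepsilon l}+\frac{l}{(\lambda+\varepsilon l)^2}\Big)g_x(t)\leq C\Big(\frac1\lambda+\frac{\Vert m\Vert}{\varepsilon}+\frac{1}{\lambda\varepsilon}\Big)g_x(t)\ .
\]
For a large constant $C_0$, this is at most $g_x(t)/2$ in each of two cases: when $\lambda=\varepsilon=C_0$, and when $m=0$, $\varepsilon\leq1$ and $\lambda=C_0/\varepsilon$. The first term of (\ref{volterra}) is at most $g_x(t)/2$ for a large constant $C'$, because $1+t\leq\ee^{\lambda t}$. So $g$ is a supersolution of the finite Volterra system (\ref{volterra}), whose kernel is non-negative. By iteration, $c\leq g$ on $[0,1/\varepsilon]$.

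The first case proves Theorem \ref{thm LR} (ii). For (i), fix $x$. If $t\leq\sqrt l$, take $\varepsilon=l^{-1/2}$ in the second case, which gives $c_x(t)\leq C'\rho(x-z)\exp((C_0+1)t\sqrt l)$. If $t>\sqrt l$ the assertion is trivial, since $\rho(x-z)\ee^{3t\sqrt l}\geq1$.\ \rule{0.5em}{0.5em}

\subsection{Stability in Mean Square}

Let $\omega$ be any state, assumed translation-invariant if $\Lambda=\Z^3$. For a family $\psi=(\psi_x)$ of vectors or numbers on a finite sample, put
\[
\av{\psi}^2\doteq\frac1{|\Lambda|}\sum_{x\in\Lambda}\Vert\psi_x\Vert^2\ .
\]
In the homogeneous case, our families of vectors satisfy $\psi_x=U_x\psi_0$ and our families of numbers are constant. We then put $\av{\psi}\doteq\Vert\psi_0\Vert$, and we note that $(K*\psi)_0=\hat K(\bk)\psi_0$ for summable $K$. In both cases, by Lemma \ref{lem kernel} (ii) and Plancherel's theorem or the spectral theorem,
\begin{equation}
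\av{(K^a-K^{a'})*\psi}\leq C\av{\psi}\qquad\text{if $\psi$ vanishes outside }\Lambda\ .\label{plancherel}
\end{equation}

Let $\tau,\tau'$ be two evolutions on $\Lambda$ with the same sign function, with cutoffs $r(\cdot),r'(\cdot)$ and external fields $f,f'$. Their \emph{defect} is
\begin{equation}
D_x(t)\doteq\tau'_t\big(F^{r(t)}_x-F^{r'(t)}_x\big)+f(t,x)-f'(t,x)\ .\label{defect}
\end{equation}
It is computed along $\tau'$ alone.

\begin{proposition}[Stability estimate]\label{prop stab}\mbox{}\newline
There are constants $C_1$ and $T_0\in(0,1]$, with $C_1T_0\leq1/2$, such that the following holds. If $3\leq R<\infty$ and $r(\cdot),r'(\cdot)\geq R$ then, for every local $A$ and $t\leq T_0$,
\[
\av{\mathbf{1}_{\Lambda^A}(x)\,(\tau_t-\tau'_t)(A_x)\Omega}\leq C_A\int_0^tR^{C_1(t-s)}\Big(\av{D(s)\Omega}+\frac1R\Big)\dd s\ .
\]
Here $\Lambda^A$ is the set of sites at distance more than $C_A$ from $\Z^3\setminus\Lambda$.
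\end{proposition}

\begin{proof}
We work on $[0,T_1]$ with $T_1\doteq1/(2C_0)$, and we write $\Delta_t\doteq\tau_t-\tau'_t$.

\step{1} The far field is almost central. Let $\theta,\theta'\in\{\tau_s,\tau'_s:s\leq T_1\}$. Then $\theta'^{-1}\circ\theta$ is the endpoint of an evolution of duration at most $1/C_0$. By Theorem \ref{thm LR} (ii), its final polarization satisfies $\Vert[\sP_z,b^\nu_y]\Vert\leq C\langle z-y\rangle^{-2}$ for $y\in\Lambda^\circ$. For $a\geq R$, Equations (\ref{Ecomm})--(\ref{field}), Lemma \ref{lem kernel} (i) and the Cauchy--Schwarz inequality give
\begin{equation}
\Vert[\theta(F^a_x-F^R_x),\theta'(b^\nu_y)]\Vert\leq CR^{-3}+C\sum_z(R+|x-z|)^{-3}\langle z-y\rangle^{-2}\leq CR^{-3/2}\ .\label{central}
\end{equation}

\step{2} Equation (\ref{motion}) produces multiplications from the right, which the norm $\Vert\cdot\,\Omega\Vert$ does not control. We therefore use a larger set of vectors. Let $\cW_n$ be the set of products of at most $n$ factors $\tau_s(b^\nu_y)$ or $\tau'_s(b^\nu_y)$, each with arbitrary $s\leq T_1$, $y\in\Lambda^\circ$ and $\nu$. The empty product is included. Define
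\[
d_x(t)\doteq\sup_{n\geq0}\ \sup_{W\in\cW_n}2^{-n}\Vert\Delta_t(\bb_x)W\Omega\Vert\ ,\qquad\tilde d_x(t)\doteq d_x(t)+\int_0^td_x(s)\dd s
\]
for $x\in\Lambda^\circ$, and $d_x\doteq\tilde d_x\doteq0$ otherwise. These functions are bounded and continuous in $t$. In the homogeneous case they do not depend on $x$. By (\ref{pol}), the two polarizations satisfy
\begin{equation}
\Vert(\sP_x(t)-\sP'_x(t))W\Omega\Vert\leq C2^n(\cN*\tilde d(t))_x\ ,\qquad W\in\cW_n\ ,\label{Pdiff}
\end{equation}
and, by (\ref{field}), $\Delta_t(F^a)=-K^a*(\sP(t)-\sP'(t))$ for every cutoff $a$.

The difference of the total fields entering $\bM$ and $\bM'$ at the site $x$ is $\Delta_t(F^R_x)+\Xi_x(t)$, where
\begin{align*}
\Xi_x(t)&\doteq\tau_t(F^{r(t)}_x-F^R_x)-\tau'_t(F^{r'(t)}_x-F^R_x)+f(t,x)-f'(t,x)\\
&=\Delta_t(F^{r(t)}_x-F^R_x)+D_x(t)\ .
\end{align*}
For the near field, (\ref{Pdiff}) gives
\begin{equation}
\Vert\Delta_t(F^R_x)W\Omega\Vert\leq C2^n(|K^R|*\cN*\tilde d(t))_x\ ,\qquad W\in\cW_n\ .\label{near}
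\end{equation}
For the far field, we commute the first expression for $\Xi$ through $W$ by (\ref{central}), and we apply (\ref{plancherel}) and (\ref{Pdiff}) to the second one:
\begin{equation}
\Vert\Xi_x(t)W\Omega\Vert\leq\Vert\Xi_x(t)\Omega\Vert+\frac{Cn}{R}\ ,\qquad\av{\Xi(t)\Omega}\leq C\av{\tilde d(t)}+\av{D(t)\Omega}\ .\label{far}
\end{equation}

\step{3} Subtract the two equations (\ref{motion}):
\[
\partial_t\Delta_t(\bb_x)=-i\sigma\bM_x\Delta_t(\bb_x)-i\sigma(\bM_x-\bM'_x)\tau'_t(\bb_x)+i\sigma\sum_y\Delta_t([h_y,\bb_x])\ .
\]
Expand the last term with the rule
\begin{equation}
\Delta_t(AA')=\tau_t(A)\Delta_t(A')+\Delta_t(A)\tau'_t(A')\ .\label{leibniz}
\end{equation}
Apply the equation to $W\Omega$, for a fixed $W\in\cW_n$, and use (\ref{duhamel}). In each source term, the difference acts on a bounded linear combination of vectors in $\cW_{n+1}\Omega$. We insert (\ref{near}), the first bound in (\ref{far}) and $|Z^r-Z^{r'}|\leq C/R$. After dividing by $2^n$ and taking the supremum, we find for $x\in\Lambda^\circ$ that
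\[
d_x(t)\leq C\int_0^t\Big((\cN*d(s))_x+(\cN*|K^R|*\cN*\tilde d(s))_x+\sum_{u\in Q}\Vert\Xi_{x+u}(s)\Omega\Vert+\frac1R\Big)\dd s\ .
\]
Now take the averaged norm. Young's inequality, the bound $\sum|K^R|\leq C\log R$, the second bound in (\ref{far}) and $t\leq1$ yield a constant $C_1$ such that
\[
\av{d(t)}\leq C_1\log R\int_0^t\av{d(s)}\dd s+C\int_0^t\Big(\av{D(s)\Omega}+\frac1R\Big)\dd s\ .
\]
By Gr\"{o}nwall's inequality, $\av{d(t)}$ obeys the asserted bound. We set $T_0\doteq\min(T_1,1/(2C_1))$.

\step{4} Every local element is a polynomial in the bilinears $a^*_{x,\mathrm{s}}a_{y,\mathrm{t}}$. Each bilinear is an iterated commutator of bilinears with $|x-y|\leq1$, and these lie in translates of $\cA_Q$. So $A$ is a polynomial in finitely many $b^\nu_y$. By (\ref{leibniz}), $\Vert\Delta_t(A_x)\Omega\Vert\leq C_A\sum_yd_{x+y}(t)$ for $x\in\Lambda^A$, where $y$ runs over a finite set that depends only on $A$.
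\end{proof}

We will apply this estimate after an initial stage $\theta$ common to both evolutions, that is, in the state $\omega\circ\theta$. Its vector norms are $\Vert\theta(\cdot)\Omega\Vert$, and the constants are the same.

\subsection{Construction of the Bulk Dynamics\label{sect proof bulk}}

In this subsection all evolutions are homogeneous. For a translation-invariant state,
\[
\Vert(E^a_0-E^{a'}_0)\Omega\Vert^2=\int_{k\neq0}\frac{|\zeta(k)|^2}{|k|^4}\,|\chi(ak)-\chi(a'k)|^2\,\mu_\omega(\mathrm{d}k)\ .
\]
Since $|\zeta(k)|$ is comparable to $|k|$, dominated convergence and Fatou's lemma show that
\begin{equation}
\omega\in\mathfrak{S}\quad\Longleftrightarrow\quad E^a_0\Omega\text{ converges as }a\to\infty\ .\label{energy}
\end{equation}
Fix $\omega\in\mathfrak{S}$. By (\ref{field}) and Lemma \ref{lem kernel} (ii), every evolution satisfies
\begin{equation}
\tau_t(F^a_0-F^{a'}_0)\Omega=\big((E^a_0-E^{a'}_0)\Omega,0\big)-(\hat G^{a'}-\hat G^a)(\bk)\,\sP_0(t)\Omega\ .\label{tail}
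\end{equation}

\begin{lemma}[Control of the far field]\label{lem tail}\mbox{}\newline
\emph{(i)} For every evolution and $s\leq t$, $\ \Vert(\sP_0(t)-\sP_0(s))\Omega\Vert\leq C\int_s^t(1+|f|)$.\newline
\emph{(ii)} Let $\gamma^n$ be evolutions with a common sign function. Suppose that $\gamma^n_s(A)\Omega$ converges for all $s\leq t$ and $A\in\cA$. Then
\[
\lim_{a'\to\infty}\ \limsup_{n\to\infty}\ \sup_{a\geq a'}\Vert\gamma^n_t(F^a_0-F^{a'}_0)\Omega\Vert=0\ .
\]
\end{lemma}

\begin{proof}
(i) The electric component is clear. By (\ref{quadratic}), $[H^r_\Lambda,m^j]$ equals $-\sum_l(B^r_0)_l[m^l,m^j]$ up to a term of norm at most $C(1+|f|)$. Moving $B^r_0$ to the right costs a bounded term, since only its summand at the origin fails to commute. Finally, $\Vert\tau_s(B^r_0)\Omega\Vert=\Vert\hat K^r_{\mathrm{m}}(\bk)\tau_s(m)\Omega\Vert\leq C$.

(ii) The vectors $\sP^n_0(t)\Omega$ converge, by dominated convergence. The operators $\hat G^a(\bk)$ are uniformly bounded and tend to zero strongly. Now use (\ref{energy}) and (\ref{tail}).
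\end{proof}

\begin{lemma}[Convergence on the cyclic vector]\label{lem cauchy}\mbox{}\newline
For every approximating sequence and $A\in\cA$, $\tau^n_t(A)\Omega$ converges uniformly for $t\in[0,T]$. The limit $V^f_t(A)$ is independent of the sequence, and it is continuous in $t$ and in $f\in L^1$.
\end{lemma}

\begin{proof}
Assume uniform convergence on $[0,T']$ for all $A$, which is trivial for $T'=0$. We extend it to $T''\doteq\min(T'+T_0,T)$. Fix $R\geq3$ and a partition $T'=t_0<\cdots<t_p=T''$ with $\int_{t_j}^{t_{j+1}}(1+|f|)\leq1/R$ for all $j$.

Let $\gamma^n$ follow $\tau^n$ up to time $T'$. Afterwards, let it have the sign $\sigma$, the field $f$ and, on $(t_j,t_{j+1}]$, a finite cutoff $R_j\geq R$ that is independent of $n$. Thus $\gamma^n_t=\tau^n_{T'}\circ\tau'_{t-T'}$ for $t\geq T'$, with $\tau'$ independent of $n$. The elements $\tau'_s(A)$ form a norm-compact set. Hence, however the $R_j$ are chosen, $\gamma^n_t(A)\Omega$ converges uniformly in $t$.

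We choose the $R_j$ recursively. Up to time $t_j$, $\gamma^n$ involves only $R_0,\ldots,R_{j-1}$. So Lemma \ref{lem tail} (ii) provides $R_j\geq R$ with
\[
\limsup_{n\to\infty}\ \sup_{a\geq R_j}\Vert\gamma^n_{t_j}(F^a_0-F^{R_j}_0)\Omega\Vert<\frac1R\ .
\]
By (\ref{tail}) and Lemma \ref{lem tail} (i), this vector moves by at most $C/R$ during $[t_j,t_{j+1}]$. For large $n$ we have $\min r_n\geq\max_jR_j$, and therefore
\[
\Vert\gamma^n_t(F^{r_n(t)}_0-F^{R_j}_0)\Omega\Vert\leq\frac CR\ ,\qquad t\in(t_j,t_{j+1}],\ j<p\ .
\]
In the state $\omega\circ\tau^n_{T'}$, the defect between the continuation of $\tau^n$ and $\tau'$ thus has averaged norm at most $C/R+|f_n(t)-f(t)|$. For local $A$, Proposition \ref{prop stab} gives
\[
\limsup_{n\to\infty}\ \sup_{t\in[T',T'']}\Vert(\tau^n_t-\gamma^n_t)(A)\Omega\Vert\leq C_AR^{-1/2}\ .
\]
Since $R$ is arbitrary, $\tau^n_t(A)\Omega$ is uniformly Cauchy on $[0,T'']$. This extends to all $A$ by density, and finitely many such steps reach $T$.

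Interlacing two approximating sequences shows that their limits agree. Continuity in $t$ follows from uniform convergence. If $f_n\to f$, choose constant cutoffs $r_n\to\infty$ with $\sup_t\Vert\tau^n_t(A)\Omega-V^{f_n}_t(A)\Vert\leq1/n$. This gives continuity in $f$, uniformly in $t$.
\end{proof}

\begin{lemma}[Composition and cyclicity]\label{lem concat}\mbox{}\newline
If $(\theta^n)$ is approximating for the shifted data $\sigma(t+\cdot)$ and $f(t+\cdot)$, then
\begin{equation}
V^f_{t+s}(A)=\lim_{n\to\infty}V^f_t(\theta^n_s(A))\ .\label{concat}
\end{equation}
Moreover, $V^f_t(\cA)$ is dense in $\cH$.
\end{lemma}

\begin{proof}
Let $\tau^n$ have the field $f$ and a constant cutoff $r_n\geq n$, so large that $\tau^n_t(\theta^n_s(A))\Omega$ is within $1/n$ of $V^f_t(\theta^n_s(A))$. Running $\tau^n$ up to time $t$ and then $\theta^n$ gives an approximating sequence, and (\ref{concat}) follows from Lemma \ref{lem cauchy}.

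Now continue the data on $[0,t]$ by their reversal on $[t,2t]$. With a constant cutoff, the evolution at time $2t$ is the identity. So the left-hand side of (\ref{concat}) for $s=t$ is $A\Omega$, which therefore lies in the closure of $V^f_t(\cA)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm bulk}]
For $A,A'\in\cA$,
\begin{equation}
\tau^n_t(A)V^f_t(A')=\tau^n_t(AA')\Omega+\tau^n_t(A)\big(V^f_t(A')-\tau^n_t(A')\Omega\big)\longrightarrow V^f_t(AA')\ .\label{strong}
\end{equation}
By Lemma \ref{lem concat}, the uniformly bounded operators $\tau^n_t(A)$ converge strongly. The limit is a representation with cyclic vector $\Omega$, which proves (i).

Translations in this representation are implemented by the same group $U$. So $(\cH,\tau^{\omega,f}_t,\Omega)$ is the cyclic representation of $\omega^f_t$, with unchanged $U$, and ergodicity is preserved. By Lemma \ref{lem tail} (ii), $V^f_t(E^a_0)$ is Cauchy as $a\to\infty$. Hence $\omega^f_t\in\mathfrak{S}$, by (\ref{energy}). The scalar product of (\ref{concat}) with $\Omega$ is the composition law in (ii). Assertion (iii) follows from this law, because the evolutions with constant cutoff and $f=0$ form groups and act affinely on states.
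\end{proof}

\subsection{Well-Posedness of the Self-Consistency Equation\label{sect proof sc}}

\begin{lemma}[Regularity of the constitutive law]\label{lem law}\mbox{}\newline
The vector $\cP_t[f]$ depends only on $f|_{[0,t]}$, is continuous in $f\in L^1$, and satisfies
\begin{equation}
|\cP_t[f]|\leq C(1+t)\ ,\qquad|\cP_t[f]-\cP_s[f]|\leq C\int_s^t(1+|f|)\ ,\qquad s\leq t\ .\label{law1}
\end{equation}
If $f=f'$ on $[0,T']$ and $t\in[T',T'+T_0]$ then, for every $R\geq3$,
\begin{equation}
|\cP_t[f]-\cP_t[f']|\leq C\int_{T'}^tR^{C_1(t-s)}\Big(|f(s)-f'(s)|+\frac1R\Big)\dd s\ .\label{law2}
\end{equation}
\end{lemma}

\begin{proof}
The first assertions follow from Lemmata \ref{lem tail} (i) and \ref{lem cauchy}. For (\ref{law2}), take two evolutions with the same constant cutoff $r\geq R$ and the fields $f,f'$. They coincide up to time $T'$ and their defect is $f-f'$. Apply Proposition \ref{prop stab} to the components of $J$ and $m$, integrate in time for $J$, and let $r\to\infty$.
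\end{proof}

\begin{proof}[Proof of Theorem \ref{thm sc}]
Here constants may depend on $\cO$, $T$ and $f^\ext$. A bounded measurable map from $[0,T]$ to $L^2(\cO;\R^6)$ defines an element of $L^2(\cO;L^1([0,T];\R^6))$. So $X\mapsto\cP_t[f(\cdot,X)]$ is measurable, by Lemma \ref{lem law}.

Suppose that (\ref{sc}) is uniquely solved on $[0,T']$, which is trivial for $T'=0$, and let $T''\doteq\min(T'+T_0,T)$. Call a bounded measurable extension to $[0,T'']$ an $\eta$-solution if it satisfies (\ref{sc}) at each time up to an error of $L^2(\cO)$-norm at most $\eta$. Let $z(t)$ be the $L^2(\cO)$-distance between two $\eta$-solutions. By (\ref{law2}) and $\Vert\Pi\Vert=1$,
\[
z(t)\leq2\eta+C\int_{T'}^tR^{C_1(t-s)}\Big(z(s)+\frac1R\Big)\dd s\ .
\]
Gr\"{o}nwall's inequality, applied to $R^{-C_1(t-T')}(z(t)+1/R)$, yields
\begin{equation}
z(t)\leq CR^{1/2}(\eta+R^{-1})\ ,\qquad t\leq T'',\ R\geq3\ .\label{osgood}
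\end{equation}
Taking $\eta=0$ and $R\to\infty$ proves uniqueness.

For existence, put $t_j\doteq T'+j\eta$ and define recursively
\begin{equation}
f^\eta(t)\doteq f^\ext(t)-\Pi\big(\mathbf{1}_\cO\cP_{t_j}[f^\eta]\big)\ ,\qquad t\in(t_j,t_{j+1}]\ .\label{euler}
\end{equation}
By (\ref{law1}), $f^\eta$ is uniformly bounded in $L^2(\cO)$ and is a $C\eta$-solution. By (\ref{osgood}) with $R=1/\eta$, the family is uniformly Cauchy as $\eta\to0$. Its limit solves (\ref{sc}) by (\ref{law2}), and it is continuous in time by (\ref{law1}). Finitely many steps reach $T$.
\end{proof}

\subsection{Convergence of Finite Samples\label{sect proof limit}}

Let $\omega$ be as in Theorem \ref{thm limit}. Constants may now depend on $\omega$, $\cO$ and $T$. For $\psi\in\ell^2(\Z^3;\cH^6)$, define
\[
(I_L\psi)(X)\doteq U_{-x}\psi_x\ ,\qquad x=\lfloor LX\rfloor\ ,\ X\in\R^3\ ,
\]
so that $\Vert I_L\psi\Vert^2_{L^2}=L^{-3}\sum_x\Vert\psi_x\Vert^2$. In the next lemma, $\Pi$ acts on the variable $X$, while $P_\Omega$ and $\bk$ act on $\cH$.

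\begin{lemma}[Two-scale limit of the far field]\label{lem two}\mbox{}\newline
Let $r<\infty$. If $I_L\psi^L\to\Psi$ in $L^2(\R^3;\cH^6)$, then $I_L(G^r*\psi^L)\to(\Pi P_\Omega+\hat G^r(\bk))\Psi$ in the same space.
\end{lemma}

\begin{proof}
Let $u$ be a Hilbert-space-valued $L^2$-function whose Fourier transform is supported in a fixed ball. For large $L$, Parseval's identity gives
\begin{equation}
L^{-3}\sum_x\Vert u(x/L)\Vert^2=\Vert u\Vert^2_{L^2}\ .\label{parseval}
\end{equation}
Applying this to $u(\cdot+y/L)-u$ and integrating over $y\in[0,1)^3$, we see that $u(\lfloor L\,\cdot\rfloor/L)\to u$ in $L^2$.

All operators involved are bounded uniformly in $L$. By linearity and density it therefore suffices to treat $\psi^L_x=g(x/L)U_x\Theta$, with $\hat g\in C_c^\infty(\R^3)$ and $\Theta\in\cH^6$, for which $\Psi=g\Theta$. By Parseval's identity and the spectral theorem, $U_{-x}(G^r*\psi^L)_x=u_L(x/L)$, where
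\[
\hat u_L(\xi)=\hat g(\xi)\,\hat G^r(\bk+\xi/L)\Theta\ .
\]
Let $\xi\neq0$. As $L\to\infty$, $\hat G^r(k+\xi/L)$ tends to $\hat G^r(k)$ if $k\neq0$, and to $\hat\Pi(\xi)$ if $k=0$. By ergodicity and dominated convergence, $u_L$ converges in $L^2$ to $u\doteq(\Pi P_\Omega+\hat G^r(\bk))g\Theta$. It remains to apply (\ref{parseval}) to $u_L-u$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm limit}]
Write $x=\lfloor LX\rfloor$ and $V^X_t\doteq V_t^{f(\cdot,X)}$. Since the boundary of $\cO$ is a null set, $L^{-3}|\Lambda_L|\to|\cO|$, and only $o(L^3)$ sites lie within a fixed distance of the boundary of $\Lambda_L$. Such sites do not affect the limits of uniformly bounded families below. We first prove that
\begin{equation}
U_{-x}\tau^L_t(A_x)\Omega\longrightarrow V^X_t(A)\quad\text{in }L^2(\cO;\cH)\ ,\qquad A\in\cA\ .\label{goal}
\end{equation}
This is trivial at $t=0$. Assume it for all $t\leq T'$, and let $T'\leq t\leq T''\doteq\min(T'+T_0,T)$.

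\step{1} We define a short-range approximation in a classical field. Put $\cP(t)\doteq\mathbf{1}_\cO\cP_t[f]$, which is continuous from $[0,T]$ to $L^2(\R^3;\R^6)$ by (\ref{law1}). For integers $r\geq3$, let $\Pi_r$ have the symbol $\chi(\xi/r)\hat\Pi(\xi)$, and set
\[
f^r\doteq f^\ext-\Pi_r\cP\ .
\]
This field is regular, because $\chi(\xi/r)$ and $\chi(\xi/r)/|\xi|$ are square-integrable. By (\ref{sc}), $f^r\to f$ in $C([0,T];L^2(\cO;\R^6))$. Let $\gamma^{L,r}$ be the evolution on $\Lambda_L$ that follows $\tau^L$ up to time $T'$ and afterwards has the cutoff $r$ and the field $f^r$, acting as in (\ref{scaling}). We write $\gamma^{L,r}_t=\tau^L_{T'}\circ\theta^{L,r}_{t-T'}$.

\step{2} We compute its limit. Let $\theta^{X,r}$ be the homogeneous evolution with cutoff $r$ and field $f^r(T'+\cdot,X)$. For $X\in\cO$ and a fixed cube $\Gamma$, we have $x+\Gamma\subseteq\Lambda_L$ for large $L$. On this cube, the lattice field converges to $f^r(\cdot,X)$ uniformly in time. By Proposition \ref{prop SR} and gauge invariance,
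\[
\alpha_{-x}\circ\theta^{L,r}_s(A_x)\longrightarrow\theta^{X,r}_s(A)\quad\text{in norm, as }L\to\infty\ .
\]
The right-hand side is norm-continuous on the closure of $\cO$, so it is a uniform limit of simple functions of $X$. Hence (\ref{goal}) at time $T'$ gives
\begin{equation}
U_{-x}\gamma^{L,r}_t(A_x)\Omega\longrightarrow V^{X,r}_t(A)\doteq V^X_{T'}\big(\theta^{X,r}_{t-T'}(A)\big)\quad\text{in }L^2(\cO;\cH)\ .\label{limL}
\end{equation}
Every subsequence of $(f^r)$ has a further subsequence along which $f^r(\cdot,X)\to f(\cdot,X)$ in $L^1$ for almost all $X$. By (\ref{concat}) and dominated convergence,
\begin{equation}
V^{X,r}_t(A)\longrightarrow V^X_t(A)\quad\text{in }L^2(\cO;\cH)\ ,\text{ as }r\to\infty\ .\label{limr}
\end{equation}
For times $s\leq T'$, both limits hold with $V^{X,r}_s\doteq V^X_s$. Consequently, the polarization $\sP^{L,r}$ of $\gamma^{L,r}$ satisfies
\[
I_L\big(\sP^{L,r}(t)\Omega\big)\longrightarrow\Psi^r(t)\doteq\mathbf{1}_\cO(X)\Big(\int_0^tV^{X,r}_s(J)\dd s\ ,\ V^{X,r}_t(m)\Big)
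\]
in $L^2(\R^3;\cH^6)$. As $r\to\infty$, $\Psi^r(t)$ converges to a limit $\Psi(t)$ with $P_\Omega\Psi(t)=\cP(t)\Omega$.

\step{3} We estimate the defect between the continuation of $\tau^L$ and $\theta^{L,r}$, in the state $\omega\circ\tau^L_{T'}$. By (\ref{defect}) and (\ref{field}), it is represented at $y\in\Lambda_L$ by the vector
\[
\big((E^\infty_y-E^r_y)\Omega,0\big)-\big(G^r*\sP^{L,r}(t)\Omega\big)_y+\big(\Pi_r\cP(t)(y/L)+o(1)\big)\Omega\ .
\]
Here $o(1)$ refers to $L\to\infty$ at fixed $r$, uniformly in $t$ and $y$. By (\ref{normal}) and Lemma \ref{lem kernel} (i), the first term has norm at most $Cr^{-1/2}$. By Lemma \ref{lem two}, the upper limit as $L\to\infty$ of the averaged norm of the defect is at most
\[
Cr^{-1/2}+C\big\Vert(\Pi P_\Omega+\hat G^r(\bk))\Psi^r(t)-\Pi_r\cP(t)\Omega\big\Vert_{L^2}\ .
\]
This expression is bounded uniformly in $r$ and $t$. It tends to zero as $r\to\infty$, because $\hat G^r(\bk)\to0$ and $\Pi_r\to\Pi$ strongly, and because $P_\Omega\Psi(t)=\cP(t)\Omega$.

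At fixed $r$, the averaged norm of the defect is bounded uniformly in $t$ and in large $L$. So we may integrate in time, by Fatou's lemma and dominated convergence. For local $A$ and any fixed $R\geq3$, Proposition \ref{prop stab} gives
\[
\limsup_{r\to\infty}\ \limsup_{L\to\infty}\ \av{(\tau^L_t-\gamma^{L,r}_t)(A_y)\Omega}\leq C_AR^{-1/2}\ .
\]
The left-hand side does not depend on $R$, so it vanishes. Together with (\ref{limL}) and (\ref{limr}), this proves (\ref{goal}) up to time $T''$ for local $A$, and then for all $A$ by density. Finitely many steps reach $T$.

\step{4} Fix $t$. The algebra $\cA$ is separable. Hence every sequence $L\to\infty$ has a subsequence along which, for almost every $X$, the convergence (\ref{goal}) holds in $\cH$ for all $A$ at once. For such $X$, the argument of (\ref{strong}) and Lemma \ref{lem concat} show that $\alpha_{-x}\circ\tau^L_t\circ\alpha_x(A)$ converges strongly to $\tau_t^{\omega,f(\cdot,X)}(A)$. The theorem follows by dominated convergence.
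\end{proof}

\section{Ellipsoidal Samples as Mean-Field Models\label{sect ellipsoid}}

Let $\cO$ be an ellipsoid. A classical fact of potential theory, see, e.g., \cite{BGW}, is that $\Pi(\mathbf{1}_\cO c)=(\mathsf{N}\oplus\mathsf{N})c$ on $\cO$ for every $c\in\R^6$. The symmetric $3\times3$ matrix $\mathsf{N}$ is the depolarization tensor, which equals $\frac13$ times the identity for a ball.

\begin{corollary}[Self-consistency equation of an ellipsoid]\mbox{}\newline
If $\cO$ is an ellipsoid and $f^\ext$ does not depend on $X$, then neither does the field of Theorem \ref{thm limit}. It is the unique continuous $\R^6$-valued solution to
\[
f(t)=f^\ext(t)-\Big(\mathsf{N}\int_0^t\omega^f_s(J)\dd s\ ,\ \mathsf{N}\,\omega^f_t(m)\Big)\ .
\]
\end{corollary}

\begin{proof}
By induction, the approximations (\ref{euler}) do not depend on $X\in\cO$, so neither does their limit. For such fields, (\ref{sc}) is the displayed equation.
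\end{proof}

This equation has the structure found in \cite[Theorem 6.5]{BP1} for mean-field models. The bulk dynamics of Theorem \ref{thm bulk} takes the place of the short-range dynamics, and the mean-field coupling is supplied by the shape of the sample.

That coupling has a visible effect even without an applied field. Take spin-$\frac12$ dipoles with $h=0$, $q=0$ and $f^\ext=0$, the $m^j$ being the Pauli matrices. Let $\omega$ be ergodic, with magnetization $\bar m\doteq\omega(m)$. For a homogeneous evolution with cutoff $r$ and magnetic field $\beta(t)$, Equation (\ref{quadratic}) shows that
\[
\partial_t\omega(\tau_t(m))-2\,\omega(\tau_t(m))\times\beta(t)
\]
is a fixed linear combination of scalar products between components of $\tau_t(m)\Omega$ and of $\hat K^r_{\mathrm{m}}(\bk)\tau_t(m)\Omega$. We integrate in time and let $r\to\infty$. By Lemmata \ref{lem kernel} (ii) and \ref{lem cauchy}, the limiting scalar products are continuous in $t$, and at $t=0$ they depend only on $\omega$. Since $\beta(0)=-\mathsf{N}\bar m$, we obtain
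\[
\partial_t\omega^f_t(m)\big|_{t=0}=c(\omega)-2\,\bar m\times\mathsf{N}\bar m\ ,
\]
with $c(\omega)$ independent of $\cO$. The last term vanishes for a ball, and it is non-zero whenever $\bar m\neq0$ is not an eigenvector of $\mathsf{N}$. It is the demagnetizing torque of Kittel's theory of ferromagnetic resonance \cite{Kittel}. The thermodynamic limit of the dynamics thus depends on the shape of the sample, although the free energy in zero field does not \cite{Griffiths}.

\end{document}
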